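\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\left\langle #1\right\rangle_S}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

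\begin{document}
\title[Completeness for the focusing long range NLS]
{A completeness theorem for long range scattering of the focusing
nonlinear Schr\"odinger equation with critical nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of arbitrary size, with finite energy and variance, to the
focusing Schr\"odinger equation with the long range critical nonlinearity
$|u|^{2/d}u$, in every dimension $d\ge2$. We prove that a solution is
asymptotic in $L^2$ to a modified free wave with $\widehat{u_+}\in L^4$ if and
only if its velocity distribution $t^d|u(t,ty)|^2$ converges weakly, along one
sequence of times, to a square integrable function. No smallness, symmetry or
rate of decay is assumed, and the phase correction is given explicitly by the
final state. The main tool is a virial estimate with a weight selected by a
minimization problem. It shows that the binding energy of a solution is almost
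nondecreasing. Together with a transport inequality, this turns the
integrability of the limit into the free rate of decay.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the behavior as $t\to\infty$ of large solutions to
\begin{equation}\label{NLS}\tag{NLS}
 i\partial_tu+\tfrac12\Delta u=-|u|^{\frac2d}u,\qquad u(0)=u_0\in\Sigma,
\end{equation}
where $(t,x)\in\R^{1+d}$, $d\ge2$, and
$\Sigma=\{\phi\in H^1(\R^d);\ x\phi\in L^2\}$. All these solutions are global
and bounded in $H^1$. The power is critical for scattering: nontrivial
solutions are not asymptotically free \cite{B,C}, and the free wave has to be
replaced by
\begin{equation}\label{Ozawa}
 (it)^{-\frac d2}e^{i\frac{|x|^2}{2t}}\,\widehat{u_+}\Big(\frac xt\Big)
 \exp\Big(i\Big|\widehat{u_+}\Big(\frac xt\Big)\Big|^{\frac2d}\log t\Big).
\end{equation}

Scattering theory asks two questions. The first is whether a given $u_+$ is
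attained by some solution. For small $u_+$ and $d\le3$ this was answered by
Ozawa \cite{Oz} and Ginibre and Ozawa \cite{GO}. Masaki and Miyazaki \cite{MM}
treated general critical homogeneous nonlinearities for $d\le2$, and gave
conditions under which only the gauge-invariant term $|u|^{2/d}u$ affects the
asymptotics. For that term, smallness was removed by Kawamoto and Mizutani
\cite{KM} in the defocusing one dimensional case, and by Shen and Wu \cite{SW}
for both signs and $d\le3$.

The second question is that of completeness: \emph{which solutions behave in
this way?} For $d=1$ the equation is integrable, and inverse scattering applies
\cite{DZ,BJM}. For $d\ge2$, modified scattering is known for small data when
$d\le3$ (Hayashi and Naumkin \cite{HN}), and for nonvanishing data with a strong
quadratic oscillation (Cazenave and Naumkin \cite{CN}). Georgiev and Ozawa
\cite{GeO1,GeO2} studied general large solutions of the \emph{defocusing}
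equation. They obtained a completeness result for $d\le2$ under the hypothesis
$\norm{u(t)}_\infty\le Ct^{-d/2}$, and convergence of a modified profile in
weaker topologies without it. In the short range case there are scattering
criteria valid for both signs. They assume a space-time bound \cite{CW} or a
weighted bound that is uniform in time \cite{KMMV,BFGV}.

For the focusing equation not every solution scatters, since there are
solitons. Moreover, the pseudo-conformal law, which gives the free decay rate of
the potential energy in the defocusing case, gives no decay at all. Linear
theory suggests what to aim for. There, completeness means that every state in
the absolutely continuous subspace is a scattering state. A nonlinear equation
has no spectral measure, but it has the \emph{velocity distribution}
\[
 \varrho(t,y)=t^d|u(t,ty)|^2 .
\]
It tends to a Dirac mass for a soliton, and to $|\widehat{u_+}|^2$ for
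\eqref{Ozawa}. We prove that absolute continuity of the limit, with a square
integrable density, is enough for modified scattering. Our only hypothesis is
the following.

\begin{assumption}\label{A}
There are $t_n\to\infty$ and $f\in L^2(\R^d)$ such that $\varrho(t_n)\to f$ in
the sense of distributions.
\end{assumption}

This gives no rate and no bound on $|u|$. A priori it allows, for example, a
solution made of a growing number of small dense clumps, whose velocities become
equidistributed. The main task is to exclude such behavior.

\subsection{Main result}
We write $p=2/d$, $q=2+p$ and $\norm{\cdot}_r=\norm{\cdot}_{L^r(\R^d)}$. For
$u_+\in L^2$ and $t\ge1$ put
\begin{equation}\label{up}
\begin{aligned}
 \Theta(t)&=\int_1^t\big(e^{\Delta/\tau}|\widehat{u_+}|^2\big)^{\frac1d}
 \frac{d\tau}{\tau},\\
 u_{\rm p}(t,x)&=(it)^{-\frac d2}e^{i\frac{|x|^2}{2t}}
 \big(\widehat{u_+}\,e^{i\Theta(t)}\big)\Big(\frac xt\Big).
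\end{aligned}
\end{equation}
This is a regularized form of \eqref{Ozawa}, suited to rough final states. Note
that $\Theta(t)/\log t\to|\widehat{u_+}|^{2/d}$ almost everywhere.

\begin{theorem}\label{main}
Let $d\ge2$ and $u_0\in\Sigma$, and let $u$ solve \eqref{NLS}. Then
Assumption \ref{A} holds if and only if there is $u_+\in L^2$ with
$\widehat{u_+}\in L^4$ such that
\begin{equation}\label{conv}
 \lim_{t\to\infty}\norm{u(t)-u_{\rm p}(t)}_2=0 .
\end{equation}
In that case $|\widehat{u_+}|^2=f$ and
\begin{equation}\label{apriori}
 \sup_{T\ge1}\int_T^{2T}\norm{u(t)}_q^q\,dt
 +\int_1^\infty\norm{(x+it\nabla)u(t)}_2^2\,\frac{dt}{t^2}\le C,
\end{equation}
where $C$ depends only on $d$ and on upper bounds for $\norm{u_0}_\Sigma$ and
$\norm f_2$. If in addition
\begin{equation}\label{Dini}
 \int_0^1\norm{e^{s\Delta}f-f}_1\,\frac{ds}s<\infty,
\end{equation}
then, after a change of the argument of $\widehat{u_+}$, \eqref{conv} holds with
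$u_{\rm p}$ replaced by \eqref{Ozawa}.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge2$.
\begin{enumerate}
\item If $u_0\in\Sigma$ and
$\liminf_{t\to\infty}t^{d(\frac12-\frac1r)}\norm{u(t)}_r<\infty$ for some
$r\in[4,\infty]$, then \eqref{conv} holds for some $u_+$.
\item For each $R>0$, the set of $u_0$ for which \eqref{conv} holds with
$\norm{\widehat{u_+}}_4\le R$ is closed in $\Sigma$.
\end{enumerate}
\end{corollary}

The first step of the proof is a dichotomy that needs no hypothesis.

\begin{theorem}\label{gap}
Let $d\ge2$ and $u_0\in\Sigma$. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\displaystyle\liminf_{t\to\infty}\ \sup_{x_0\in\R^d}
\int_{|x-x_0|\le1}|u(t,x)|^2dx>0$.
\item[(b)] The measures $\varrho(t,y)\,dy$ converge weakly as $t\to\infty$, and
\[
 \frac1T\int_T^{2T}\norm{u(t)}_q^q\,dt\le CT^{-\frac2{d+2}}\qquad(T\ge1),
\]
where $C$ depends only on $d$ and on an upper bound for $\norm{u_0}_\Sigma$.
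\end{enumerate}
\end{theorem}

\begin{remark}
If $\langle x\rangle^{d/4}u_+\in L^2$, then $f=|\widehat{u_+}|^2$ belongs to
$L^2$ and satisfies \eqref{Dini}. Thus, for $d\ge2$, the class of final states
in Theorem \ref{main} contains those used in \cite{GO,MM,SW}. Condition
\eqref{Dini} alone holds as soon as $\sqrt f\in H^\eps$ for some $\eps>0$.
\end{remark}

\begin{remark}
We obtain no rate in \eqref{conv}, and we do not know whether $f\in L^2$ can be
weakened to $f\in L^1$. We do not describe the solutions in case (a). The proof
uses the conservation of mass and the pseudo-conformal law, so it does not cover
the non-gauge-invariant terms allowed in \cite{MM}.
\end{remark}

Building a virial weight as an extremum over decompositions into clusters is an
idea of Graf \cite{Gr} from linear $N$-body scattering; see also \cite{D}. We
construct a version for a continuous mass distribution, where the number of
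clusters is unbounded. Theorem \ref{gap} is analogous to the estimates of
Marchal and Saari \cite{MS} in celestial mechanics. The velocity distribution
was recently used by Jia \cite{J} to study the non-scattering part of solutions
to the focusing $H^{1/2}$-critical equation.

Section \ref{sec:outline} reduces the proof to two propositions. Section
\ref{sec:key} collects the tools, and Sections \ref{sec:virial} and
\ref{sec:profile} prove the propositions. The theorems and the corollary are
proved in Section \ref{sec:main}.

\section{Outline of the proof}\label{sec:outline}

We may assume $M:=\norm{u_0}_2^2>0$. We use the following standard facts
\cite[Chapters 6 and 7]{C}. The solution belongs to $C(\R;\Sigma)$, depends
continuously on $u_0$, conserves mass, and obeys the virial and pseudo-conformal
identities recalled below. Moreover,
\begin{equation}\label{basic}
 \norm{u(t)}_{H^1}+t^{-1}\norm{xu(t)}_2\le C\qquad(t\ge1).
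\end{equation}
Constants may depend on $d$ and on an upper bound for $\norm{u_0}_\Sigma$.

As in \cite{TY}, set $s=1/t\in(0,1]$ and
$u(t,x)=(it)^{-d/2}e^{i|x|^2/2t}v(s,x/t)$. Then $v\in C((0,1];\Sigma)$ and
\begin{equation}\label{veq}
 i\partial_sv=\tfrac12\Delta v+s^{-1}F(v),\qquad F(z)=|z|^pz .
\end{equation}
The density $\rho(s)=|v(s)|^2=\varrho(1/s)$ satisfies
\begin{equation}\label{cont}
 \partial_s\rho=\dv J,\qquad J=\Im(\bar v\nabla v).
\end{equation}
If $a\in C^4(\R^d)$ is real and bounded together with its derivatives, the
virial identity reads $s^2\frac{d^2}{ds^2}\int a\rho=\cV_s[a]$, where
\begin{equation}\label{virial}
 \cV_s[a]=s^2\int\nabla^2a(\nabla v,\nabla\bar v)
 -\frac{s^2}4\int(\Delta^2a)\rho-\frac s{d+1}\int(\Delta a)|v|^q .
\end{equation}

Define
\[
 D(s)=\norm{\nabla v(s)}_2=\norm{(x+it\nabla)u(t)}_2,\qquad
 K=\tfrac12s^2D^2,
\]
\[
 P=\frac{d}{d+1}\,s\norm v_q^q=\frac d{d+1}\norm u_q^q,\qquad \cE=P-K .
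\]
Here $K$ is the kinetic energy relative to the uniform expansion $x/t$. We call
$\cE$ the \emph{binding energy}. The pseudo-conformal law is
\begin{equation}\label{pc}
 (\cE/s)'=-\tfrac12D^2,\qquad\text{that is,}\qquad s\cE'=P-2K .
\end{equation}
Therefore $\cE(s)=\Lambda(s)+O(s)$, where
\[
 \Lambda(s)=s\Big(1+\frac12\int_s^1D(\sigma)^2d\sigma\Big).
\]
The function $\Lambda(s)/s\ge1$ is nonincreasing, and $\Lambda$ is bounded
because $\cE\le P\le C$. Our aim is to prove $\Lambda(s)\le Cs$.

Fix $0\le\theta\in C_c^\infty(\frac12,1)$ with
$\int\theta(\sigma)\,d\sigma/\sigma=1$. For $0<S\le1$ put
\[
 \av g=\int_{S/2}^Sg(s)\frac{ds}s,\qquad
 \beta(S)=\int\cE(s)\,\theta\Big(\frac sS\Big)\frac{ds}s .
\]
We have $\frac12\Lambda(S)\le\Lambda(s)\le2\Lambda(S/2)$ on $[S/2,S]$, and
$\av K\le2\Lambda(S/2)$. Hence
\begin{equation}\label{compare}
 \Lambda(S)\le2\beta(S)+CS,\qquad \beta(S)+\av{K+P}\le C\Lambda(S/2).
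\end{equation}
By \eqref{pc},
\begin{equation}\label{betaprime}
 S\beta'(S)=\int(P-2K)\,\theta\Big(\frac sS\Big)\frac{ds}s .
\end{equation}

For an isolated bound clump, the virial theorem makes the time average of $P-2K$
nonpositive. So the binding energy should not decrease as $t$ grows, except
through the attraction between pieces that are being pulled apart. The next
proposition makes this quantitative.

Let $0\le\delta\le1$. A countable family $(\chi_j,\ell_j)$ is called
\emph{$(S,\delta)$-admissible} if $0\le\chi_j\in C^\infty(\R^d)$,
$\sum_j\chi_j=1$, $\ell_j\ge\sqrt S$, and
\[
 |\nabla^k\chi_j|\le C_*(\delta/\ell_j)^k\quad(1\le k\le4),\qquad
 \sum_j\mathbf 1_{\supp\chi_j}\le C_* .
\]
Here $C_*$ is a large fixed constant depending only on $d$. When $\delta=0$ we
allow only the family consisting of the single function $\chi=1$.

\begin{proposition}\label{P1}
Let $(\chi_j,\ell_j)$ be $(S,\delta)$-admissible. Put
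\[
 m_j(s)=\int\chi_j\rho(s),\qquad
 \Xi(s)=SM+\sum_jm_j\Big(\frac{Sm_j}{\ell_j}\Big)^{\frac2{d+1}} .
\]
Then
\[
 S\beta'(S)\le C\delta\av{K+P}+C\av{\sum\nolimits_j\ell_j^2m_j}
 +C_\delta\av{\Xi+\sqrt{\Xi K}},
\]
where $C$ depends only on $d$, and $C_\delta$ only on $d$ and $\delta$.
\end{proposition}

The proposition is used twice. With $\chi=1$ it gives Theorem \ref{gap}. With
scales $\ell_j$ adapted to the maximal function of $f$, it gives
$\Lambda(s)\le Cs$. The reason is that a large mass $m_j$ must later spread out
in order to produce the density $f$, and this costs kinetic energy. The second
proposition completes the argument.

\begin{proposition}\label{P2}
Suppose that $D\in L^2(0,1)$, and that $\rho(s)\,dy$ converges weakly to $f\,dy$
as $s\to0$, with $f\in L^2$. Then \eqref{conv} holds for some $u_+$ with
$|\widehat{u_+}|^2=f$.
\end{proposition}

\section{Key estimates}\label{sec:key}

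\subsection{Weights adapted to a measure}
We need a bounded function of one variable whose second derivative is at most
$1$, and is close to $1$ wherever a given measure is concentrated.

Fix $0\le\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$, and let
$\eta_\eps=\eps^{-1}\eta(\cdot/\eps)$. For $0<\eps\le\ell/4$ set
\[
 b(r)=\tfrac12\dist(r,\ell\Z+\ell/2)^2,\qquad b_\eps=\eta_\eps*b .
\]
Then $b_\eps''=1-h_\eps$ with $h_\eps=\ell\sum_{n\in\Z}\eta_\eps(\cdot-n\ell)$.
Let $\cF_\eps$ be the set of functions
\begin{equation}\label{phi}
 \phi(r)=\frac1\ell\int_0^\ell
 \Big(b_\eps(r-z(\zeta))+\frac12(z(\zeta)-\zeta)^2\Big)d\zeta,
\end{equation}
where $z$ is Borel and $|z(\zeta)-\zeta|\le\ell/2$. This set is bounded in
$C^4(\R)$, and its elements satisfy
\begin{equation}\label{phibd}
 0\le\phi\le\ell^2/4,\qquad|\phi'|\le\ell/2 .
\end{equation}
If $z$ is kept fixed and $\eps$ is replaced by $\eps/2$, then $\phi$ changes by
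at most $\ell\eps$.

\begin{lemma}\label{weight}
Let $\nu$ be a nonnegative measure on $\R$ of mass $m<\infty$. The minimum of
$\int\phi\,d\nu$ over $\cF_\eps$ is attained at a function $\phi$ for which
$\omega=1-\phi''$ satisfies
\begin{equation}\label{omega1}
 0\le\omega\le2,\qquad\eps|\omega'|+\eps^2|\omega''|\le C,
\end{equation}
\begin{equation}\label{omega2}
 \int_I\omega\,d\nu\le\frac{12m\eps}\ell
 \quad\text{for every interval $I$ of length }\eps .
\end{equation}
\end{lemma}

\begin{proof}
The proof is a contact set argument of Alexandrov--Bakelman--Pucci type. If
$m=0$, take $z(\zeta)=\zeta$, so that $\omega=1$. Otherwise let
\[
 \psi(z)=\frac1m\int b_\eps(r-z)\,d\nu(r).
\]
This function is smooth and $\ell$-periodic, with $|\psi'|\le\ell/2$ and
$\psi''\le1$. For $\zeta\in\R$ let $z(\zeta)$ be the smallest minimizer of
$\psi(z)+\frac12(z-\zeta)^2$. It is nondecreasing, and
$z(\zeta+\ell)=z(\zeta)+\ell$. With $g(z)=z+\psi'(z)$, the first and second
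order conditions are
\[
 g(z(\zeta))=\zeta,\qquad
 z(\zeta)\in Z:=\{g'\ge0\}=\Big\{z;\ \int h_\eps(r-z)\,d\nu(r)\le2m\Big\}.
\]
In particular $|z(\zeta)-\zeta|\le\ell/2$, and \eqref{phi} defines a minimizer
in $\cF_\eps$.

We have $0\le g'\le2$ on $Z$. For a Borel set $E$, the set
$\{\zeta;\ z(\zeta)\in E\}$ is contained in $g(E\cap Z)$, so its measure is at
most $2|E\cap Z|$. Hence the image of Lebesgue measure under $z$ has a density
$\omega_0$ with $0\le\omega_0\le2\cdot\mathbf 1_Z$. By periodicity,
\[
 \omega(r)=\frac1\ell\int_0^\ell h_\eps(r-z(\zeta))\,d\zeta
 =\int_\R\eta_\eps(r-z(\zeta))\,d\zeta=(\eta_\eps*\omega_0)(r).
\]
This gives \eqref{omega1}. Finally, $\int_I\eta_\eps(r-z)\,d\nu(r)$ is at most
$2m/\ell$ for $z\in Z$, and vanishes for $z$ outside an interval of length
$3\eps$. Integration against $\omega_0$ gives \eqref{omega2}.
\end{proof}

\subsection{Regularization at the parabolic scale}
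Time-dependent regularization at this scale is used in the final state problem
in \cite{HWN,MM,SW}. In the Cauchy problem it corresponds to the wave packet
testing of \cite{IT}. Let $H_s=e^{s\Delta}$, with kernel $\Gamma_s$, and let
$\cM$ be the centered Hardy--Littlewood maximal operator.

In this subsection we assume the hypotheses of Proposition \ref{P2}. Note that
$f\ge0$ and $\int f=M$ by \eqref{basic}. Put
\[
 f_s=H_sf,\qquad\bar D(s)=\frac1s\int_0^sD(\sigma)\,d\sigma .
\]
By Hardy's inequality, $\bar D\in L^2(0,1)$.

\begin{lemma}\label{dev}
For $0<\sigma\le s\le1$ and $\tau\in\{s/2,s\}$,
\[
 \norm{(H_\tau\rho(\sigma))^{1/2}-f_\tau^{1/2}}_2\le Cs^{1/2}\bar D(s).
\]
\end{lemma}

\begin{proof}
By \eqref{cont} and the Cauchy--Schwarz inequality,
\[
 |\partial_\sigma H_\tau\rho|\le(H_\tau\rho)^{1/2}
 \Big(\frac{|\nabla\Gamma_\tau|^2}{\Gamma_\tau}*|\nabla v|^2\Big)^{1/2}.
\]
Since $H_\tau\rho>0$ and $\int|\nabla\Gamma_\tau|^2/\Gamma_\tau=d/(2\tau)$, we
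get $\norm{\partial_\sigma(H_\tau\rho)^{1/2}}_2\le C\tau^{-1/2}D(\sigma)$.
Integrate in $\sigma$, using that $H_\tau\rho(\sigma)\to f_\tau$ pointwise as
$\sigma\to0$.
\end{proof}

We abbreviate $L^2((0,1)\times\R^d)$ to $L^2_{s,y}$.

\begin{lemma}\label{orth}
Let $A\ge1$, and let $E$ be a set of finite measure on which $\cM f\le A$. Let
$c(s,y)$ be a bounded function with $\nabla c\in L^2_{s,y}$ that vanishes where
$f_s>2A$. Let $G(s,y)$ be a vector field with $|G|\le(1+f_s)^{1/2}g$ for some
$g\in L^2_{s,y}$. Then
\[
 \int_{s_0}^1c(s)\dv H_{s/2}G(s)\,ds
\]
converges in $L^1(E)$ as $s_0\to0$.
\end{lemma}

\begin{proof}
We have $cG\in L^2_{s,y}$. The identity
$\int_0^\infty\norm{\nabla H_{s/2}\varphi}_2^2\,ds=\norm\varphi_2^2$ and duality
give
\[
 \Big\lVert\int_{s_0}^{s_1}\dv H_{s/2}(cG)\,ds\Big\rVert_2^2
 \le\int_{s_0}^{s_1}\norm{cG}_2^2\,ds .
\]
So $\int_{s_0}^1\dv H_{s/2}(cG)\,ds$ converges in $L^2$. It remains to treat
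\[
 \big(c\dv H_{s/2}G-\dv H_{s/2}(cG)\big)(y)
 =\int(c(y)-c(y-h))\,\nabla\Gamma_{s/2}(h)\cdot G(y-h)\,dh .
\]
The translate of $\Gamma_s$ by $h$ has a radially decreasing majorant with
integral at most $C(1+|h|/\sqrt s)^d$. Thus
$f_s(y-h)\le CA(1+|h|/\sqrt s)^d$ for $y\in E$. The $L^1(E)$ norm of the last
display is therefore at most
\[
 C_A\norm{\nabla c(s)}_2\norm{g(s)}_2
 \int|h||\nabla\Gamma_{s/2}(h)|\Big(1+\frac{|h|}{\sqrt s}\Big)^{\frac d2}dh
 \le C_A\norm{\nabla c(s)}_2\norm{g(s)}_2 .
\]
This is integrable on $(0,1)$.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{sec:virial}

In this section constants do not depend on $u$. We fix $j$, omit it from the
notation, and let $s\in[S/2,S]$. Put $U=\supp\chi$, $L=\ell/S$, and
\[
 K_U=s^2\int_U|\nabla v|^2,\qquad P_U=s\int_U|v|^q,\qquad
 \xi=m\big(S+(m/L)^{\frac2{d+1}}\big).
\]
The sum of $\xi$ over all $j$ is $\Xi$.

\medskip\noindent
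\emph{Step 1: the minimization problem.}
Choose $c_0=c_0(d)\in(0,\frac14]$ so that $\chi$ oscillates by at most
$\delta/2$ on every cube of side $c_0\ell$. For $n\ge0$ let
$\eps_n=c_02^{-n}\ell$, and consider the weights
\begin{equation}\label{a}
 a=\chi a_0,\qquad a_0(y)=4d\ell\eps_n+\sum_{k=1}^d\phi_k(y_k),\qquad
 \phi_k\in\cF_{\eps_n}.
\end{equation}
Let $Y_n(s)$ be the minimum of $\int a\rho(s)$ over these weights. It is
attained by choosing each $\phi_k$ as in Lemma \ref{weight}, with $\nu$ the
$k$-th marginal of $\chi\rho(s)\,dy$. Define
\[
 \cG(s)=\min_{n\ge0}\,(Y_n(s)+\pi_n),\qquad
 \pi_0=0,\quad\pi_{n+1}=\pi_n+d\ell\eps_n2^{n(d+1)}L^{-d}.
\]
By \eqref{phibd},
\begin{equation}\label{Gbd}
 0\le\cG\le Y_0\le C\ell^2m .
\end{equation}

The constant in $a_0$ and the penalty $\pi_n$ make the minimum select a width
$\eps_n$ suited to the mass $m(s)$. Indeed, the observation after \eqref{phibd}
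gives
\[
 d\ell\eps_nm\le Y_n-Y_{n+1}\le3d\ell\eps_nm .
\]
So $Y_n+\pi_n$ is increasing once $2^{n(d+1)}>3ML^d$, and only finitely many $n$
compete, uniformly in $s$. Let $n$ be a minimizing index. Comparison with $n+1$
gives $mL^d\le2^{n(d+1)}$. If $n\ge1$, comparison with $n-1$ gives
$2^{(n-1)(d+1)}\le3mL^d$. Write $\eps=\eps_n$ and
$\kappa=S/\eps=2^n/(c_0L)$. Since $L^{-2}\le S$, we obtain
\begin{equation}\label{kappa}
 \frac{m\eps}\ell=\frac m{L\kappa}\le\kappa^d,\qquad m\kappa^2\le C\xi .
\end{equation}

On $[S/2,S]$, the function $\cG$ is the minimum of a family of $C^2$ functions
with uniformly bounded second derivatives. Hence it is semiconcave. It has a
second order expansion at almost every $s$, and its distributional second
derivative is at most its pointwise second derivative $\cG''$. At such a point
$s$, let $a$ be the minimizing weight described above. The function
$\sigma\mapsto\int a\rho(\sigma)+\pi_n$ touches $\cG$ from above at $s$, so
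\begin{equation}\label{touch}
 s^2\cG''(s)\le\cV_s[a].
\end{equation}
In particular, we never differentiate the minimizing weight in time.

\medskip\noindent
\emph{Step 2: the virial of the minimizing weight.}
Let $\omega_k(y)=1-\phi_k''(y_k)$. By \eqref{phibd} and \eqref{omega1},
\[
 |a_0|\le C\ell^2,\qquad|\nabla a_0|\le C\ell,\qquad
 |\nabla^{2+k}a_0|\le C\eps^{-k}\quad(k=0,1,2).
\]
Also $|\nabla\chi|^2\le C\ell^{-2}\chi$, because $\chi\ge0$ and
$|\nabla^2\chi|\le C\ell^{-2}$. Consequently,
\[
 \nabla^2a=\chi\operatorname{diag}(1-\omega_k)+O(\delta)\mathbf 1_U,\qquad
 |\Delta^2a|\le C(\eps^{-2}\chi+\ell^{-2}\mathbf 1_U).
\]
Insert this into \eqref{virial}. The terms $-s^2\chi\omega_k|\partial_kv|^2$ are
nonpositive and may be dropped. Using \eqref{kappa}, we find
\begin{equation}\label{Vbd}
\begin{aligned}
 \cV_s[a]\le{}&\int\chi\Big(s^2|\nabla v|^2-\frac d{d+1}\,s|v|^q\Big)
 +C\delta(K_U+P_U)\\
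 &+C\xi+CS\int_U\rho+s\sum_{k=1}^d\int\chi\omega_k|v|^q .
\end{aligned}
\end{equation}

\medskip\noindent
\emph{Step 3: the last term.}
Fix $k$ and tile $\R^d$ by cubes $Q$ of side $\eps$, parallel to the axes. The
cubes with $\sup_Q\chi\le\delta$ contribute at most $2\delta P_U$ to
$s\int\chi\omega_k|v|^q$. On the remaining cubes $\chi\ge c_\delta$, where
$c_\delta=\delta/2$ if $\delta>0$ and $c_\delta=1$ if $\delta=0$. These cubes
lie in $U$, and their masses $m_Q=\int_Q\rho$ add up to at most $m/c_\delta$.

Put $n_Q=\int_Q\chi\omega_k\rho$. By \eqref{omega1}, \eqref{omega2} and
\eqref{kappa}, we have $n_Q\le\min(2m_Q,12\kappa^d)$. Since $d\ge2$,
\[
 n_Qm_Q^{2/d}\le(2m_Q)^{1-\frac2d}(12\kappa^d)^{\frac2d}m_Q^{2/d}
 \le C\kappa^2m_Q .
\]
The Cauchy--Schwarz inequality and the Gagliardo--Nirenberg inequality on $Q$
give
\begin{align*}
 \int_Q\chi\omega_k|v|^q
 &\le Cn_Q^{1/2}\Big(\int_Q|v|^{2+\frac4d}\Big)^{1/2}\\
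 &\le C\big(n_Qm_Q^{2/d}\big)^{1/2}
 \Big(\int_Q|\nabla v|^2+\eps^{-2}m_Q\Big)^{1/2}.
\end{align*}
Sum over the remaining cubes, and use $s/\eps\le\kappa$ and \eqref{kappa}. This
yields
\begin{equation}\label{tension}
 s\int\chi\omega_k|v|^q\le2\delta P_U+C_\delta\big(\xi+\sqrt{\xi K_U}\big).
\end{equation}

\medskip\noindent
\emph{Step 4: conclusion.}
By semiconcavity and \eqref{Gbd},
\[
 \int s^2\cG''\,\theta\Big(\frac sS\Big)\frac{ds}s
 \ge\int\cG\,\frac{d^2}{ds^2}\Big(s\,\theta\Big(\frac sS\Big)\Big)ds
 \ge-C\av{\ell^2m}.
\]
Combine this with \eqref{touch}, \eqref{Vbd} and \eqref{tension}, and sum over
$j$. The first terms on the right of \eqref{Vbd} add up to $2K-P$. By the
bounded overlap of the supports and the Cauchy--Schwarz inequality, the other
terms add up to at most $C\delta(K+P)+C_\delta(\Xi+\sqrt{\Xi K})$. In view of
\eqref{betaprime}, the proposition follows. \qed

\section{Proof of Proposition \ref{P2}}\label{sec:profile}

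Put
\[
 V(s)=H_sv(s),\qquad R(s)=(H_s\rho(s))^{1/2},\qquad
 \Phi(s)=\int_s^1f_\sigma^{1/d}\,\frac{d\sigma}\sigma .
\]
Then $|V|\le R$. By Plancherel's theorem and Lemma \ref{dev},
\begin{equation}\label{quad}
 \int\Big(R^2-|V|^2+(R-f_s^{1/2})^2\Big)dy\le Cs\,(D^2+\bar D^2).
\end{equation}
For $A\ge1$ let
\[
 E_A=\{y;\ \cM f(y)\le A,\ \text{and }f_s(y)\ge1/A\text{ for all }0<s\le1\}.
\]
These sets have finite measure and increase with $A$. Their union is $\{f>0\}$
up to a null set. On $E_A$ we have $1/A\le f_s\le A$. We first show that
$e^{-i\Phi}V$ converges in $L^1(E_A)$ as $s\to0$.

By \eqref{veq},
\begin{equation}\label{Veq}
 \partial_s(e^{-i\Phi}V)=e^{-i\Phi}\Big[\big(1-\tfrac i2\big)\Delta V
 -\frac is\big(H_sF(v)-f_s^{1/d}V\big)\Big].
\end{equation}
Let $T$ be the nearest point projection of $\C$ onto $\{|z|\le2\sqrt A\}$. Take
a real $\zeta\in C_c^\infty(0,2A)$ equal to $1$ on $[1/A,A]$, and define
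\[
 \tilde\Phi(s)=\int_s^1\zeta(f_\sigma)f_\sigma^{1/d}\frac{d\sigma}\sigma,\qquad
 c_1=\zeta(f_s)e^{-i\tilde\Phi},\qquad
 c_2=\frac1d\,c_1f_s^{\frac1d-1}T(V).
\]
Note that $c_1=e^{-i\Phi}$ on $E_A$. At each $y\in E_A$ apply Lemma \ref{taylor}
to the function $v(s)$ and the probability measure $\Gamma_s(y-y')\,dy'$, with
$a=f_s(y)^{1/2}$. Then \eqref{Veq} becomes
\begin{equation}\label{Veq2}
 \partial_s(e^{-i\Phi}V)=\big(1-\tfrac i2\big)c_1\Delta V
 -ic_2\frac{R^2-f_s}s+\mathcal R\qquad\text{on }E_A,
\end{equation}
and \eqref{quad} shows that $\mathcal R\in L^1((0,1)\times E_A)$.

We have $\nabla f_s\in L^2_{s,y}$ because $f\in L^2$. Further,
\[
 \norm{\nabla\tilde\Phi(s)}_2\le C_A\int_s^1\norm{\nabla f_\sigma}_2
 \frac{d\sigma}\sigma,
\]
so $\nabla\tilde\Phi\in L^2_{s,y}$ by the dual Hardy inequality. Finally,
$\norm{\nabla T(V)}_2\le D$. Hence both $c_1$ and $c_2$ satisfy the hypotheses of
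Lemma \ref{orth}. That lemma applies to the first term in \eqref{Veq2}, since
$\Delta V=\dv H_{s/2}(H_{s/2}\nabla v)$.

For the second term, \eqref{cont} gives
\[
 \frac{R^2-f_s}s=\dv H_{s/2}\tilde G,\qquad
 \tilde G(s)=\frac1s\int_0^sH_{s/2}J(\sigma)\,d\sigma .
\]
We have
$|H_{s/2}J(\sigma)|\le(H_{s/2}\rho(\sigma))^{1/2}(H_{s/2}|\nabla v(\sigma)|^2)^{1/2}$,
and the last factor has $L^2$ norm $D(\sigma)$. By Lemma \ref{dev},
\[
 |\tilde G|\le f_{s/2}^{1/2}\,g_1+g_2,\qquad
 \norm{g_1(s)}_2\le\bar D(s),\qquad\norm{g_2(s)}_1\le Cs^{1/2}\bar D(s)^2,
\]
with nonnegative $g_1,g_2$. Split $\tilde G=G_1+G_2$ so that
$|G_1|\le f_{s/2}^{1/2}g_1$ and $|G_2|\le g_2$. Since $f_{s/2}\le2^{d/2}f_s$,
Lemma \ref{orth} applies to $G_1$. For $G_2$ we have
$\norm{\dv H_{s/2}G_2}_1\le C\bar D^2$, which is integrable. This proves the
convergence in $L^1(E_A)$.

Let $Z$ be the resulting limit on $\{f>0\}$, extended by zero. Since $D$ and
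$\bar D$ are square integrable, the right side of \eqref{quad} tends to zero
along some sequence $s_n\to0$. Then $|V(s_n)|^2\to f$ in $L^1$. Hence $|Z|^2=f$
and $\norm Z_2^2=M$.

Every weak $L^2$ limit point of $e^{-i\Phi}V$ equals $Z$ on $\{f>0\}$ and has
norm at most $\sqrt M$, so it is $Z$. As $\norm V_2\le\norm Z_2$, the convergence
is strong in $L^2$. By Plancherel's theorem,
$\norm{v-V}_2^2\le M-\norm V_2^2\to0$. Thus $e^{-i\Phi}v\to Z$ in $L^2$. With
$\widehat{u_+}=Z$ we have $\Phi(1/t)=\Theta(t)$, and \eqref{conv} follows. \qed

\section{Proof of main result}\label{sec:main}

Let $\gamma=2/(d+2)$. Let $W_2$ be the quadratic Wasserstein distance between
measures of mass $M$ with finite second moment. Since $\int|J|^2/\rho\le D^2$,
the continuity equation \eqref{cont} implies
\begin{equation}\label{BB}
 W_2(\rho(s'),\rho(s))\le\int_{s'}^sD(\sigma)\,d\sigma\qquad(0<s'<s\le1);
\end{equation}
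see \cite[Theorem 8.3.1]{AGS}. We also have
$\int_{S/2}^SD\le C\av K^{1/2}$, and therefore
\begin{equation}\label{w}
 w(S):=\int_0^SD(\sigma)\,d\sigma\le C\sum_{k\ge1}\Lambda(2^{-k}S)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{gap}]
By H\"older's inequality, (a) and (b) exclude each other. Apply Proposition
\ref{P1} with $\delta=0$, $\chi=1$ and $\ell=S^{\gamma/2}$. Then
$\Xi\le CS^\gamma$, so
\begin{equation}\label{first}
 S\beta'(S)\le CS^\gamma+CS^{\gamma/2}\Lambda(S/2)^{1/2}.
\end{equation}
The functions $\Lambda$ and $\beta$ are bounded. Hence
$\beta(S)-C'S^{\gamma/2}$ is nonincreasing for large $C'$, and the limit
$\beta(0+)$ exists. It is nonnegative by \eqref{compare}.

Suppose $\beta(0+)>0$. By \eqref{compare}, $\Lambda$ is bounded below by a
positive constant near $s=0$. The same is then true of $P\ge\cE$. Summing the
Gagliardo--Nirenberg inequality over cubes of diameter one gives
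\[
 \norm u_q^q\le C\norm u_{H^1}^2\,
 \sup_{x_0}\Big(\int_{|x-x_0|\le1}|u|^2\Big)^{p/2},
\]
and (a) follows.

Suppose $\beta(0+)=0$, and let $\Lambda^*(S)=\sup_{s\le S}\Lambda(s)$.
Integrating \eqref{first} and using \eqref{compare}, we get
$\Lambda^*(S)\le CS^\gamma+CS^{\gamma/2}\Lambda^*(S)^{1/2}$. So in this case
\begin{equation}\label{caseb}
 \beta(0+)=0,\qquad\Lambda(S)\le CS^\gamma .
\end{equation}
The estimate in (b) follows from \eqref{compare}. By \eqref{BB} and \eqref{w},
$\rho(s)$ converges in $W_2$ to a measure $\mu$, and
\begin{equation}\label{Wmu}
 W_2(\rho(s),\mu)\le w(s). \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If \eqref{conv} holds with $\widehat{u_+}\in L^4$, then
$\varrho(t)\to|\widehat{u_+}|^2$ in $L^1$, and Assumption \ref{A} follows.

Conversely, suppose that Assumption \ref{A} holds. From now on constants may
also depend on an upper bound for $\norm f_2$. The second moments of
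$\varrho(t)$ are bounded by \eqref{basic}. In case (a), therefore, every weak
limit point of $\varrho(t)$ would have an atom. So we are in case (b), and
\eqref{caseb} and \eqref{Wmu} hold with $\mu=f\,dy$.

\medskip\noindent
\emph{Step 1: a partition adapted to $f$.}
Let $0<\alpha\le\delta\le1$ and $0<S\le1$. Define
\[
 r(y)=\inf_{y'\in\R^d}\Big\{S^{1/2}(1+\cM f(y'))^{1/2}+\alpha|y-y'|\Big\}.
\]
This function is $\alpha$-Lipschitz, and $S\le r^2\le S(1+\cM f)$. By the
maximal theorem,
\begin{equation}\label{r1}
 \int r^2d\mu\le S\big(M+C\norm f_2^2\big)\le CS .
\end{equation}
For each $y$ there is $y'$ with $|y-y'|\le2r(y)/\alpha$ and
$S\,\cM f(y')\le4r(y)^2$. Hence
\begin{equation}\label{r2}
 \mu(B(y,R))\le CS^{-1}r(y)^2R^d\qquad\text{for all }R\ge r(y)/\alpha,
\end{equation}
with $C$ independent of $\alpha$.

Choose a maximal disjoint family of balls $B(y_j,\ell_j/(20\alpha))$, where
$\ell_j=r(y_j)$. Since $r/\alpha$ is $1$-Lipschitz, the balls
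$B(y_j,\ell_j/(4\alpha))$ cover $\R^d$. On $B_j=B(y_j,\ell_j/(2\alpha))$ we have
$\ell_j/2\le r\le3\ell_j/2$, so the overlap of the $B_j$ is bounded in terms of
$d$. The usual Whitney construction gives a partition of unity with
$\supp\chi_j\subset B_j$ and $|\nabla^k\chi_j|\le C_*(\alpha/\ell_j)^k$ for
$1\le k\le4$. The family $(\chi_j,\ell_j)$ is $(S,\delta)$-admissible.

\medskip\noindent
\emph{Step 2: the transport estimate.}
Let $s\in[S/2,S]$, and let $\Pi$ be an optimal coupling of $\rho(s)\,dy$ and
$\mu$. By \eqref{Wmu}, $\int|y-y'|^2d\Pi\le w(S)^2$. From
$r(y)\le r(y')+\alpha|y-y'|$ and \eqref{r1} we obtain
\begin{equation}\label{lm}
 \sum_j\ell_j^2m_j\le4\int r^2\rho(s)\le C\big(S+\alpha^2w(S)^2\big).
\end{equation}
For each $j$ with $m_j>0$ put
\[
 e_j=\int\chi_j(y)|y-y'|^2d\Pi(y,y'),\qquad
 R_j=\frac{\ell_j}\alpha+\Big(\frac{2e_j}{m_j}\Big)^{1/2}.
\]
The measure $\chi_j(y)\,d\Pi$ has mass $m_j$. By Chebyshev's inequality, at
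least half of it is carried by pairs with $y'\in B(y_j,R_j)$. So \eqref{r2}
gives
\[
 \frac{Sm_j}{\ell_j}\le\frac{2S}{\ell_j}\,\mu(B(y_j,R_j))\le C\ell_jR_j^d .
\]
Since $\sum_je_j\le w(S)^2$, \eqref{lm} yields
$\sum_jm_jR_j^2\le C\alpha^{-2}(S+\alpha^2w(S)^2)$. By H\"older's inequality,
\begin{equation}\label{Xi}
\begin{aligned}
 \Xi(s)&\le SM+C\Big(\sum_jm_j\ell_j^2\Big)^{\frac1{d+1}}
 \Big(\sum_jm_jR_j^2\Big)^{\frac d{d+1}}\\
 &\le C\alpha^{-2}S+C\alpha^{\frac2{d+1}}w(S)^2 .
\end{aligned}
\end{equation}
The constants in \eqref{lm} and \eqref{Xi} do not depend on $\alpha$, $\delta$
or $S$.

\medskip\noindent
\emph{Step 3: the free rate of decay.}
Apply Proposition \ref{P1}. Use
$C_\delta\sqrt{\Xi K}\le\delta K+C_\delta'\Xi$ together with \eqref{compare},
\eqref{lm} and \eqref{Xi}. Choosing $\alpha$ small in terms of $\delta$, we
obtain
\begin{equation}\label{second}
 S\beta'(S)\le C\delta\big(\Lambda(S/2)+w(S)^2\big)+C_\delta S
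 \qquad(0<S\le1),
\end{equation}
where $C$ is independent of $\delta$.

Fix $S_0\in(0,1]$ and put $X=\sup_{0<S\le S_0}S^{-\gamma}\Lambda(S)$. This
number is finite by \eqref{caseb}. For $S\le S_0$, \eqref{w} gives
$\Lambda(S/2)+w(S)^2\le CXS^\gamma$. Integrate \eqref{second} from $0$, using
$\beta(0+)=0$ and \eqref{compare}. This gives
$\Lambda(S)\le C\delta XS^\gamma+C_\delta S$ for $S\le S_0$, and hence
\[
 X\le C\delta X+C_\delta S_0^{1-\gamma}.
\]
Now fix $\delta$ so that $C\delta\le\frac12$. Then
$\Lambda(S_0)\le XS_0^\gamma\le CS_0$ for every $S_0\in(0,1]$. This says that
$\int_0^1D^2\,ds\le C$. By \eqref{compare} we also have $\av P\le CS$. These two
bounds are \eqref{apriori}.

\medskip\noindent
\emph{Step 4: the profile.}
Proposition \ref{P2} now gives \eqref{conv}, with $|\widehat{u_+}|^2=f\in L^2$.
Suppose in addition that \eqref{Dini} holds. Where $f>0$ we have
$|f_s^{1/d}-f^{1/d}|\le f^{1/d-1}|f_s-f|$. Hence
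\[
 \Theta(t)-f^{1/d}\log t=\int_{1/t}^1\big(f_s^{1/d}-f^{1/d}\big)\frac{ds}s
\]
converges almost everywhere on $\{f>0\}$ to a real function $\Theta_0$. By
dominated convergence, $u$ is asymptotic in $L^2$ to \eqref{Ozawa} with
$\widehat{u_+}e^{i\Theta_0}$ in place of $\widehat{u_+}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) We have $\norm{\varrho(t)}_{r/2}=t^{d(1-2/r)}\norm{u(t)}_r^2$ and
$\norm{\varrho(t)}_1=M$. So $\varrho(t_n)$ is bounded in $L^2$ for some
$t_n\to\infty$, and a subsequence converges weakly. Theorem \ref{main} applies.

(2) Let $u_{0,n}\to u_0$ in $\Sigma$, with corresponding densities $\rho_n(s)$
and limits $f_n$, where $\norm{f_n}_2\le R^2$. We may assume that $f_n$
converges weakly in $L^2$ to some $f$. By \eqref{cont} and \eqref{apriori},
\[
 \Big|\int\varphi\,(\rho_n(s)-f_n)\Big|\le C\sqrt s\,\norm{\nabla\varphi}_\infty
 \qquad(\varphi\in C_c^\infty),
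\]
uniformly in $n$. By continuous dependence, the same bound holds for $\rho(s)$
and $f$. Thus $u$ satisfies Assumption \ref{A} with $\norm f_2\le R^2$.
\end{proof}

\appendix
\section{A pointwise estimate on the nonlinearity}

Recall that $F(z)=|z|^pz$ with $0<p\le1$, and that $T$ is the projection onto
$\{|z|\le2\sqrt A\}$.

\begin{lemma}\label{taylor}
Let $A\ge1$ and $A^{-1/2}\le a\le A^{1/2}$. Let $z$ be a square integrable
complex function on a probability space. Put $V=\mathbb Ez$ and
$R=(\mathbb E|z|^2)^{1/2}$. Then
\[
 \Big|\mathbb EF(z)-a^pV-\frac p2a^{p-2}(R^2-a^2)T(V)\Big|
 \le C_A\big(R^2-|V|^2+(R-a)^2\big).
\]
\end{lemma}

\begin{proof}
Note that $|V|\le R$ and $|\mathbb EF(z)|\le R^{1+p}$. If $|R-a|\ge a/2$, the
left side is at most $C_A(1+R^2)\le C_A'(R-a)^2$.

Let $|R-a|<a/2$. Then $T(V)=V$, and Taylor's formula gives
\[
 \Big|R^p-a^p-\frac p2a^{p-2}(R^2-a^2)\Big|\le C_A(R-a)^2 .
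\]
It remains to show that $|\mathbb EF(z)-R^pV|\le C_A(R^2-|V|^2)$. If
$|V|\le R/2$, this holds because $R^2-|V|^2\ge3/(16A)$. Otherwise
$a/4\le|V|\le3a/2$. Since $F$ is smooth away from the origin and grows at most
quadratically,
\[
 |F(z)-F(V)-F'(V)(z-V)|\le C_A|z-V|^2,
\]
where $F'$ is the real differential. The linear term has mean zero, and
$\mathbb E|z-V|^2=R^2-|V|^2$. Finally $0\le R^p-|V|^p\le C_A(R^2-|V|^2)$, which
completes the proof.
\end{proof}

\end{document}
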